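# The polynomial Carleson theorem on the integers and along the primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the discrete Carleson operator, with supremum over all real polynomial phases of bounded degree, is bounded on $\ell^p(\mathbb Z^D)$ for $1<p<\infty$. This settles a problem of Krause and Roos that was open already for quadratic phases on $\mathbb Z$. We obtain $r$-variation bounds in the truncation for every $r>2$, for both singular integrals and averages. On $\mathbb Z$ we prove the same bounds along the primes.

## 1. Introduction

Write $e(t)=e^{2\pi it}$. Fix $d,D\ge1$, and let $\mathcal P$ be the space of real polynomials on $\mathbb R^D$ of degree at most $d$.

### Previous results

On $\mathbb R^D$, singular integrals maximally modulated by $e(P)$, $P\in\mathcal P$, are bounded on $L^p$ for $1<p<\infty$. This extension of the Carleson–Hunt theorem [C, H] is due to Lie [Lie] and Zorin-Kranich [ZK]. Stein and Wainger [SW] had treated phases without linear terms. Becker, Jamneshan and Thiele [BJT] added a variation norm in the truncation.

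The basic discrete analogue is
$$\mathcal C_df(x)=\sup_{P\in\mathcal P}\Big|\sum_{n\ne0}f(x-n)\frac{e(P(n))}{n}\Big|,\qquad x\in\mathbb Z.$$
Bounds on $\ell^p$ were known in the following cases.

- Linear phases, by transference from $\mathbb R$; see [CP].
- The phases $\lambda n^2$, by Krause and Roos [KR1, KR2].
- All phases without linear terms, on $\mathbb Z^D$, by Krause [K].
- Linear phases with the von Mangoldt weight $\Lambda(|n|)$, by Fragkos, Krause, Miheisi and Sun [FKMS].

Bounding $\mathcal C_2$ is posed as a long-term goal in [KR2, §1]. It is listed as open in [BJT, §1.4], together with the harder problem of variational bounds on lattices. The new obstacle on $\mathbb Z$ is that two distant phases can correlate at all large scales if their difference has rational coefficients.

### New results

The $r$-variation of a function $\Psi$ is
$$V^r\Psi=\sup_{N_0<\dots<N_J}\big\|(\Psi(N_i)-\Psi(N_{i-1}))_i\big\|_{\ell^r}.$$
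Fix $2<r\le\infty$. For real $N\ge1$ put
$$T_Ng(x)=N^{-\kappa}\sum_{n\in\mathbb Z^D,\ |n|\le N}g(x-n)K(n),$$
in one of three cases.

**(a)** $\kappa=0$, $K(0)=0$, and $K\in C^1(\mathbb R^D\setminus\{0\})$ satisfies $|K(u)|\le|u|^{-D}$ and $|\nabla K(u)|\le|u|^{-D-1}$. Its integral over every annulus centred at $0$ vanishes. If $r=\infty$, these integrals need only be bounded by $1$.

**(b)** $\kappa=D$ and $K\equiv1$.

**(c)** $\kappa=D=1$ and $K=1_{(0,\infty)}$.

Define
$$\mathcal Vf(x)=\sup_{P\in\mathcal P}V^r\big(T_N(fe(P))(x):N\ge1\big).$$

**Theorem 1.** *For $1<p<\infty$, we have $\|\mathcal Vf\|_{\ell^p(\mathbb Z^D)}\le C_{p,r,d,D}\|f\|_{\ell^p(\mathbb Z^D)}$.*

For fixed $x$, the polynomials $n\mapsto P(x-n)$ run over all of $\mathcal P$. Also $\sup_N|T_Ng|\le|T_1g|+V^r(T_Ng)$. Hence **$\mathcal C_d$ is bounded on $\ell^p(\mathbb Z)$ for all $d$ and all $1<p<\infty$.**

**Theorem 2.** *Let $D=1$, and take either case (a) with $K(n)=1/n$, or case (c). Then Theorem 1 remains true with $K(n)$ replaced by $\Lambda(|n|)K(n)$. In particular, for $1<p<\infty$,*
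$$\Big\|\sup_{P\in\mathcal P}\sup_N\Big|\sum_{0<|n|\le N}f(x-n)\Lambda(|n|)\frac{e(P(n))}n\Big|\Big\|_{\ell^p}\le C_{p,d}\|f\|_{\ell^p}.$$

This extends [FKMS, Theorem 1.4] to every degree. The variation in [FKMS, Theorem 1.3] is taken in the frequency and is not considered here.

**Corollary 3.** *Let $S$ be an invertible measure-preserving map of a $\sigma$-finite space, and let $f\in L^p$ with $1<p<\infty$. Let $w=1$ or $w=\Lambda$. For almost every $x$, both*
$$\frac1N\sum_{n=1}^Nw(n)e(P(n))f(S^nx)\quad\text{and}\quad\sum_{0<|n|\le N}\frac{w(|n|)}ne(P(n))f(S^nx)$$
*converge as $N\to\infty$, simultaneously for all real polynomials $P$.*

Indeed, Calderón's transference principle [Cal] carries the variational bounds over to $L^p$. Finite variation implies convergence, and there are only countably many degrees. Earlier Wiener–Wintner theorems include [Les] for polynomially modulated averages on probability spaces, [F+] for averages along the primes, and [LTe, BJT] for singular integrals along flows.

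### Method

We develop two ideas.

The first is to extract greedily a short list of structured functions by means of an inverse theorem, in an argument that tolerates polynomial losses; a similar extraction appears in [FKMS]. We do this at all scales at once. The loss lets us add to each listed phase all its rational shifts with small denominator, which removes the arithmetic obstacle. The summation over scales follows the pattern of Carleson's and Hunt's original proofs, with a stopping partition as in [LTh]. No form of Carleson's theorem is assumed.

The second, from [FKMS], is to remove a Gowers-uniform error from $\Lambda$, cut the remaining denominators into small blocks, and gain a power on each block in a finite periodic model. For polynomial phases we obtain that gain by reconstructing a phase from its restrictions to two coprime progressions.

## 2. Preliminaries

Constants may depend on $d,D,r$, on Lebesgue exponents, and on the fixed parameters $A,\epsilon$ below. By a limiting argument, the inputs $f,g$ may be assumed finitely supported. The letter $F$ denotes a finite set.

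Write $V_{[a,b]}g(x)=V^r(T_Ng(x):a\le N\le b)$, which is zero if $a\ge b$. Put $V=V_{[1,\infty)}$. Variation is subadditive in $g$ and under subdivision of $[a,b]$. We also use
$$V^r\Psi\le V^2\Psi\le(V^\infty\Psi\cdot V^1\Psi)^{1/2},\qquad V^r(\Psi\Psi')\le\|\Psi\|_\infty V^r\Psi'+\|\Psi'\|_\infty V^r\Psi.\tag{1}$$

Apart from the maximal theorem and interpolation, Theorem 1 uses two quoted results.

**(Q1) The unmodulated estimate.** *For $1<m<\infty$, $\|Vg\|_m\lesssim\|g\|_m$.*

See [MSZ] for (a) and (b), and [JKRW] for (c). The case $r=\infty$ of (a) is classical and is contained in [K]. The references normalize averages by the number of lattice points. The ratio of that number to $N^D$ has total variation $O(1)$ and oscillation $O(2^{-k})$ on $[2^k,2^{k+1}]$. By (1), the change of normalization is harmless.

**(Q2) Weyl's inverse theorem** (see [K, §3 and Appendix]). *Let $0<\delta\le1/2$ and $R(n)=\sum_i\beta_in^i\in\mathcal P$. Suppose the mean of $e(R)$ on $\{1,\dots,L\}^D$ has modulus at least $\delta$. Then there is an integer $1\le q\le\delta^{-C}$ such that*
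$$\|q\beta_i\|_{\mathbb R/\mathbb Z}\le\delta^{-C}L^{-|i|}\qquad(1\le|i|\le d).$$

**Cubes.** Dyadic cubes are half-open and have side $\ell(I)\ge1$. Sums and cardinalities refer to lattice points. Let $I_k(x)$ be the dyadic cube of side $2^k$ containing $x$, and let $\lambda I$ denote the concentric dilate of $I$.

Write $J\prec I$ if $\ell(J)\le\ell(I)$ and $J\subset5I$. This relation passes to subcubes of $J$. It holds whenever $\ell(J)\le\ell(I)$ and $3J$ meets $3I$.

**Coefficients.** A *test function for $I$* is a function $\psi=\chi1_\Omega$, where $\Omega\subset3I$ is convex, $|\chi|\le1$, and $\chi$ is $\ell(I)^{-1}$-Lipschitz on $\Omega$. Put
$$[g]_I=\sup_\psi\frac1{|I|}\Big|\sum g\psi\Big|,\qquad\langle g\rangle_I=\frac1{|I|}\sum_{3I}|g|,\qquad\operatorname{size}_Ig=([g]_I\langle g\rangle_I)^{1/2}.$$
Then $[g]_I\le\operatorname{size}_Ig\le\langle g\rangle_I$. The function $Mg(x)=\sup_k\langle g\rangle_{I_k(x)}$ is comparable to the Hardy–Littlewood maximal function.

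**Phases.** Let $\|R\|_I$ be $\ell(I)$ times the Lipschitz constant of $e(R)$ on $3I\cap\mathbb Z^D$. This quantity is even and subadditive in $R$, and
$$\|R\|_J\le\frac{\ell(J)}{\ell(I)}\|R\|_I\qquad(J\subset I).\tag{2}$$
Let $\mathcal R(Q)$ consist of the polynomials in $\mathcal P$ whose coefficients lie in $[0,1)$ and have a common denominator at most $Q$. Then $|\mathcal R(Q)|\le Q^C$.

**Lemma 4.**

1. *If $\psi$ is a test function for $I$ and $\Psi(N)=\sum_{|y-x|\le N}g(y)\psi(y)$, then $\|\Psi\|_\infty+V^2\Psi\lesssim|I|\operatorname{size}_Ig$.*
2. *For $k\ge1$, $V_{[2^{k-1},2^k]}g(x)\lesssim\operatorname{size}_{I_k(x)}g$.*
3. *If $|\chi(x)|=1$ and $|\chi(y)-\chi(x)|\le\gamma|y-x|/b$ for $|y-x|\le b$, then*
$$V_{[a,b]}(g\chi)(x)\le V_{[a,b]}g(x)+C\gamma Mg(x).$$
4. *If $0<\delta\le1/2$ and $[e(R)]_I\ge\delta$, then $\|R-\rho\|_I\le\delta^{-C}$ for some $\rho\in\mathcal R(\delta^{-C})$.*

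*Proof.* Part 1. Restricting a test function to a ball gives a test function. So $\|\Psi\|_\infty\le|I|[g]_I$, while $V^1\Psi\le|I|\langle g\rangle_I$. Apply (1).

Part 2. Use part 1 and (1), with $\psi$ a constant multiple of $2^{k(D-\kappa)}K(x-\cdot)1_{3I_k(x)}$. In case (a), first cut off $K$ smoothly inside $|u|<2^{k-1}$. This does not change the increments in question.

Part 3. For $n\ne0$, the function $N\mapsto N^{-\kappa}K(n)1_{N\ge|n|}$ has total variation at most $2|n|^{-D}$. Replacing $\chi$ by $\chi(x)$ therefore costs at most
$$2\gamma b^{-1}\sum_{0<|n|\le b}|g(x-n)||n|^{1-D}\lesssim\gamma Mg(x).$$

Part 4. If $\ell(I)\lesssim1/\delta$, take $\rho=0$. Otherwise divide $3I$ into dyadic cubes of side comparable to $c\delta\ell(I)$, with $c$ small. For a test function $\chi1_\Omega$, the cubes meeting $\partial\Omega$ contribute $O(c\delta|I|)$. Replacing $\chi$ by a constant on each remaining cube has the same cost. So $e(R)$ has mean of modulus $\gtrsim\delta$ on one of the cubes.

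After an integer translation, (Q2) writes $R$ as a polynomial with common denominator at most $\delta^{-C}$, plus a polynomial with gradient at most $\delta^{-C}/\ell(I)$ on $3I$. Reduce the coefficients of the first polynomial modulo $1$. ∎

## 3. Two main lemmas

A *tile* is a pair $(I,\xi)$, where $I$ is a dyadic cube and $\xi\in\mathcal P$. The first lemma accounts for the large coefficients of $f$ with a short list of tiles.

**Lemma 5.** *Fix an integer $A\ge1$. There is $C_1=C_1(A,d,D)$ such that the following holds with $\Delta_j=2^{C_1j}$. For $|f|\le1_F$ and $j\ge1$ there are a finite set $\mathcal L_j$ of tiles and a set $E_j$, with $|E_j|\lesssim2^{-Aj}|F|$, such that:*

1. *Every tile of $\mathcal L_j$ has $\langle f\rangle_I>2^{-j}$, and*
$$\sum_{(I,\xi)\in\mathcal L_j}|I|\le\Big\|\sum_{(I,\xi)\in\mathcal L_j}1_{7I}\Big\|_2^2\le\Delta_j|F|.$$
2. *If $J$ contains a lattice point outside $E_j$ and $[fe(P)]_J>2^{-j}$, then some $(I,\xi)\in\mathcal L_j$ satisfies $J\prec I$ and $\|P-\xi\|_J\le\Delta_j$.*

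*Proof.* Put $\delta=2^{-j}$ and $\Gamma=\delta^{-A-2}$. Only finitely many cubes $J$ have $\langle f\rangle_J>\delta$. Process them in order of nonincreasing side. At $J$, keep selecting tiles $(J,P)$ as long as both of the following conditions can be met:

- fewer than $\Gamma$ previously selected tiles $(I,\xi)$ have $J\prec I$;
- $[fe(P)]_J>\delta$, and $[e(P-\xi)]_J\le1/\Gamma$ for each of those tiles.

The process stops because $J\prec J$. Let $(I_i,\xi_i)$ be the selected tiles in order, and put $\Sigma=\sum_i|I_i|$. Choose test functions $\psi_i$ for $I_i$ with $\sum fe(\xi_i)\psi_i>\delta|I_i|$.

If $i'<i$ and $\psi_i\overline{\psi_{i'}}\ne0$, then $I_i\prec I_{i'}$ and $\psi_i\overline{\psi_{i'}}/2$ is a test function for $I_i$. For each $i$ there are fewer than $\Gamma$ such $i'$. Hence
$$\Big\|\sum_ie(\xi_i)\psi_i\Big\|_2^2\le\sum_i|I_i|\Big(3^D+2\Gamma\cdot\frac2\Gamma\Big)\lesssim\Sigma.$$
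Cauchy–Schwarz gives $\delta\Sigma\lesssim|F|^{1/2}\Sigma^{1/2}$, so $\Sigma\lesssim\delta^{-2}|F|$. Therefore the set
$$E_j=\Big\{\sum_i1_{5I_i}\ge\Gamma\Big\}$$
has size $O(\delta^A|F|)$.

We have $\sum_i1_{I_i}\le\Gamma$ everywhere, as one sees by considering the last selected cube containing a given point. For $u\ge0$ we have $\sum_{7I}u\lesssim\sum_IMu$. By duality,
$$\Big\|\sum_i1_{7I_i}\Big\|_2^2\lesssim\Big\|\sum_i1_{I_i}\Big\|_2^2\le\Gamma\Sigma.$$
Now set
$$\mathcal L_j=\{(I_i,\xi_i+\rho):\rho\in\mathcal R(\Gamma^C)\},$$
with $C$ from Lemma 4(4). Assertion 1 follows if $C_1$ is large.

In the situation of assertion 2, the first selection condition never failed at $J$. Since $(J,P)$ could not be added when the process left $J$, some $i$ has $J\prec I_i$ and $[e(P-\xi_i)]_J>1/\Gamma$. Apply Lemma 4(4). ∎

The second lemma shows that smallness at each scale gives smallness over all these scales together.

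**Lemma 6.** *Given $g$ and $\sigma>0$, call a dyadic cube $J$ good if $\operatorname{size}_{J'}g\le\sigma$ for every dyadic $J'\supseteq J$. Let $a(x)$ be the least $k\ge0$ for which $I_k(x)$ is good. Then, for every dyadic $I$ and $1<m<\infty$,*
$$\sum_{x\in5I}\big(V_{[2^{a(x)},\ell(I)]}g(x)\big)^m\lesssim\sigma^m|I|.$$

*Proof.* It suffices to sum over $x\in I$ and apply the result to the $5^D$ cubes forming $5I$. We may assume $I$ is good, since otherwise the summands vanish.

*Decomposition.* Call $J$ *nearly good* if $J\subset3J'$ for a good cube $J'$ of the same side. The $3^D$ cubes forming $3I$ are nearly good. Let $\mathcal J$ be the family of their maximal dyadic subcubes that are not nearly good.

A point of $3I\setminus\bigcup\mathcal J$ lies in a nearly good unit cube, so $|g|\le\sigma$ there. Each $J\in\mathcal J$ lies in $3J'$ for a good cube $J'$ with $\ell(J')=2\ell(J)$.

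Let $h$ be obtained from $g1_{3I}$ by replacing it with its mean on each $J\in\mathcal J$. Put $b=g1_{3I}-h$. Since $|\sum_Jg|\le|J'|[g]_{J'}$, we have
$$|h|\le2^D\sigma1_{3I},\qquad\sum_Jb=0,\qquad\operatorname{size}_{J'}(b1_J)\le2\sigma.\tag{3}$$
By (Q1), $\|Vh\|_m^m\lesssim\sigma^m|I|$.

Fix $x\in I$. Let $R=C2^{a(x)}$, where $C\ge2\sqrt D$ is a fixed power of two. Lemma 4(2) gives $V_{[2^{a(x)},R]}g(x)\lesssim\sigma$. For $N\le\ell(I)$ we have $T_Ng(x)=T_Nh(x)+T_Nb(x)$. It remains to bound $V_{[R,\ell(I)]}b(x)$.

*Inner cubes.* Consider the cubes of $\mathcal J$ whose lattice points all lie within distance $R$ of $x$. In case (a) they contribute a constant to $T_Nb(x)$ for $N\ge R$. In case (b) they contribute zero. In case (c) only the cube containing $x$ can contribute, and its contribution is $c/N$ with $|c|\lesssim\sigma R$. In each case the variation is $O(\sigma)$.

*Outer cubes.* Every other $J\in\mathcal J$ satisfies
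$$N_J:=\operatorname{dist}(x,J)\ge\ell(J).$$
If $\ell(J)<2^{a(x)}$, this follows from the choice of $R$. Otherwise the cube of side $\ell(J)$ containing $x$ is good, so $J$ is disjoint from its triple.

Put $t_J=\ell(J)/N_J$ and $N_J'=N_J+\sqrt D\,\ell(J)$. The function $\beta_J(N)=T_N(b1_J)(x)$ vanishes for $N<N_J$. For $N\ge N_J'$ it vanishes in cases (b) and (c). In case (a) it then equals the constant
$$\sum_{y\in J}b(y)\big(K(x-y)-K(x-y_J)\big)=O(\sigma t_J^{D+1}),$$
where $y_J\in J$ is fixed. The bound follows from (3), because the kernel difference on $J$ is $O(\ell(J)N_J^{-D-1})$ times a test function for $J'$.

The remaining part is $\gamma_J=\beta_J1_{[N_J,N_J')}$. By (1), (3) and Lemma 4(1), $V^2\gamma_J\lesssim\sigma t_J^D$.

Let $\mathcal J_l$, $l\ge0$, consist of the outer cubes with $2^{-l-1}<t_J\le2^{-l}$. If $J\in\mathcal J_l$ and $\gamma_J(N)\ne0$, then $\ell(J)\approx2^{-l}N$, and $J$ lies within $O(2^{-l}N)$ of the sphere $|y-x|=N$. For each $N$ there are $O(2^{l(D-1)})$ such cubes. Cauchy–Schwarz in each increment gives
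$$\Big(V^2\sum_{J\in\mathcal J_l}\gamma_J\Big)^2\lesssim2^{l(D-1)}\sum_{J\in\mathcal J_l}\sigma^2t_J^{2D}\lesssim\sigma^22^{-l/2}\Phi(x),$$
where
$$\Phi(x)=\sum_{J\in\mathcal J}\Big(1+\frac{\operatorname{dist}(x,J)}{\ell(J)}\Big)^{-D-1/2}.$$
Summing over $l$ and adding the other contributions, we obtain
$$V_{[R,\ell(I)]}b(x)\lesssim\sigma(1+\Phi(x)).$$

Finally, for $u\ge0$,
$$\sum\Phi u\lesssim\sum_{J\in\mathcal J}|J|\min_JMu\le\sum_{3I}Mu\lesssim|I|^{1/m}\|u\|_{m'}.$$
Thus $\|\Phi\|_m^m\lesssim|I|$, which completes the proof. ∎

## 4. Proof of Theorem 1

Fix an integer $A\ge1$, a number $0<\epsilon\le1/4$, and $|f|\le1_F$. Take the lists of Lemma 5. Define $k_j(x,P)$ to be the largest $k$ for which some $(I,\xi)\in\mathcal L_j$ satisfies
$$I_k(x)\prec I,\qquad\|P-\xi\|_{I_k(x)}\le\Delta_j+1.\tag{4}$$
Put $k_j(x,P)=0$ if there is no such $k$.

**Proposition 7.** *Let $j_0\ge1$ and $0<\theta\le3^D$. There is a set $E$ with $|E|\lesssim2^{-Aj_0}|F|$ such that, if $x\notin E$ and $Mf(x)\le\theta$, then for every $P\in\mathcal P$,*
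$$V_{[2^{k_{j_0}(x,P)},\infty)}(fe(P))(x)\lesssim\theta^{1/2}2^{-(1/2-\epsilon)j_0}.$$

*Proof.* Put $\sigma_j=(2^{-j}\theta)^{1/2}$. For each $(I,\xi)\in\mathcal L_{j+1}$, apply Lemma 6 to $g=fe(\xi)$ and $\sigma=\sigma_j$. Let $E_j'$ be the union, over these tiles, of the sets of $x\in5I$ where the variation in Lemma 6 exceeds $2^{\epsilon j}\sigma_j$. For large $m$,
$$|E_j'|\lesssim2^{-\epsilon jm}\Delta_{j+1}|F|\lesssim2^{-Aj}|F|.$$
Set $E=\bigcup_{j\ge j_0}(E_j\cup E_j')$.

Fix $x$ and $P$ as in the statement, and write $k_j=k_j(x,P)$. If $j\ge j_0$ and $k>k_j$, Lemma 5(2) gives $[fe(P)]_{I_k(x)}\le2^{-j}$. By Lemma 4(2),
$$V_{[2^{k-1},2^k]}(fe(P))(x)\lesssim\sigma_j\qquad(k>k_j).\tag{5}$$
In particular, scales above $\sup_{j\ge j_0}k_j$ contribute nothing. The intervals $[2^{k_j},2^{k_{j+1}}]$ with $j\ge j_0$ and $k_j<k_{j+1}$ cover the rest of the range. So it suffices to prove, for each such interval,
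$$V_{[2^{k_j},2^{k_{j+1}}]}(fe(P))(x)\lesssim2^{\epsilon j}\sigma_j.\tag{6}$$

Let $(I,\xi)\in\mathcal L_{j+1}$ be a tile realizing $k_{j+1}$. Put $k'=k_{j+1}-C_2j$, where $C_2$ is a large fixed integer. By (2),
$$\|P-\xi\|_{I_k(x)}\le2^{-j}\qquad(0\le k\le k').$$
By (5), the lowest dyadic step and the highest $C_2j$ steps together cost $O(j\sigma_j)$. If nothing remains, (6) follows. Otherwise $k_j+1<k'$, and Lemma 4(3) bounds the remainder by
$$V_{[2^{k_j+1},2^{k'}]}(fe(\xi))(x)+O(2^{-j}\theta).\tag{7}$$

We claim that $J=I_{k_j+1}(x)$ is good for $fe(\xi)$ and $\sigma_j$. Suppose some $J'\supseteq J$ had $[fe(\xi)]_{J'}>2^{-j}$. Lemma 5(2) would give $(I',\xi')\in\mathcal L_j$ with $J'\prec I'$ and $\|\xi-\xi'\|_{J'}\le\Delta_j$. Then $J\prec I'$ and $\|P-\xi'\|_J\le\Delta_j+1$, contradicting the definition of $k_j$. Since also $\langle f\rangle_{J'}\le\theta$, the claim follows.

We have $x\in5I\setminus E_j'$ and $2^{k'}\le\ell(I)$. Hence the first term of (7) is at most $2^{\epsilon j}\sigma_j$. The second is $O(\sigma_j)$. This proves (6). ∎

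We now bound the distribution function of $\mathcal Vf$.

*Small values.* Apply Proposition 7 with $j_0=j$ and $\theta=4^{-D}2^{-j}$. Every tile of $\mathcal L_j$ has $\langle f\rangle_I>2^{-j}$, so $Mf>\theta$ on $5I$. Thus $Mf(x)\le\theta$ forces $k_j(x,P)=0$ for all $P$.

It follows that $\mathcal Vf\lesssim2^{-(1-\epsilon)j}$ outside $E\cup\{Mf>\theta\}$, a set of size $O(2^j|F|)$. Hence
$$|\{\mathcal Vf>\lambda\}|\lesssim\lambda^{-1/(1-\epsilon)}|F|\qquad(0<\lambda\lesssim1).$$

*Large values.* Take $j_0=j$ and $\theta=3^D$, so that $Mf\le\theta$ everywhere. Outside $E$, the scales above $2^{k_j(x,P)}$ contribute $O(1)$.

Below that scale, discard the top $C_2j$ dyadic steps, each of which costs $O(1)$. On the rest, Lemma 4(3) replaces $P$ by the phase $\xi$ in (4). For $x\notin E$ this gives
$$\mathcal Vf(x)\lesssim j+\max_{(I,\xi)\in\mathcal L_j}V(1_{7I}fe(\xi))(x).$$
By (Q1), the maximum exceeds $2^j$ on a set of size $O(2^{-jm}\Delta_j|F|)$. Taking $m$ large, we get
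$$|\{\mathcal Vf>\lambda\}|\lesssim\lambda^{-A}|F|\qquad(\lambda\gtrsim1).$$

Given $1<p<\infty$, choose $A\ge p$ and $1/(1-\epsilon)\le p$. Then $|\{\mathcal Vf>\lambda\}|\lesssim\lambda^{-p}|F|$ for all $\lambda>0$. Since $\mathcal V$ is sublinear, Marcinkiewicz interpolation of these restricted weak-type bounds proves Theorem 1. ∎

## 5. A power saving for blocks of primes

From now on $D=1$ and $K$ is as in Theorem 2. Lebesgue exponents are denoted by $s$, so that $p$ can denote a prime. For a weight $w$, define $T_N^w$, $V^w_{[a,b]}$ and $\mathcal V^w$ by replacing $K$ with $wK$.

Put $u_t=t1_{t\mathbb Z}$. Then $T^{u_t}_Ng=0$ for $N<t$, and
$$T_N^{u_t}g(a+tm)=T_{N/t}\big(g(a+t\,\cdot)\big)(m)\qquad(N\ge t).\tag{8}$$
Theorem 1, applied to each residue class, gives
$$\|\mathcal V^{u_t}f\|_s\lesssim\|f\|_s\quad\text{uniformly in }t.\tag{9}$$

We use the following interpolation principle twice.

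**(I)** Suppose a sublinear operator $\mathcal S$ has norm $O_s(1)$ on every $\ell^s$, $1<s<\infty$. Suppose also that $\|\mathcal Sf\|_{s_0}\lesssim\vartheta|F|^{1/s_0}$ whenever $|f|\le1_F$, for some $1<s_0<\infty$ and $\vartheta\le1$. Then $\|\mathcal Sf\|_s\lesssim\vartheta^c\|f\|_s$, with $c=c(s,s_0)>0$.

Indeed, Hölder's inequality gives a restricted estimate with a power of $\vartheta$ at every exponent. Marcinkiewicz interpolation then applies.

**Proposition 8.** *Let $B$ be a set of at most $H$ primes, $W=\prod_{p\in B}p$, and $L\ge W^{d+4}$. Let*
$$\nu=\sum_{p\in B}\alpha_p(u_p-1),\qquad|\alpha_p|\le1,$$
*and $w(n)=\nu(n)1_{|n|>L}$. For $1<s<\infty$ there is $c=c(s,d)>0$ such that*
$$\|\mathcal V^wf\|_s\lesssim H^{1-c}\|f\|_s.$$

*Proof.* For $N\ge L$ we have $T^w_Ng=T_N^\nu g-(L/N)^\kappa T_L^\nu g$. If $\kappa=1$, then $T_N^\nu g\to0$ as $N\to\infty$, so $|T_L^\nu g|\le V^\nu_{[L,\infty)}g$. In both cases it suffices to bound
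$$\mathcal Bf=\sup_PV^\nu_{[L,\infty)}(fe(P)).$$
By (9), $\mathcal B$ has norm $O(|B|)$ on every $\ell^s$. We may therefore assume that $|B|=H$ is large. Note that $H\le W$. Let $|f|\le1_F$.

**Step 1: lists on progressions.** Take $A=1$, $\epsilon=1/4$ and $\theta=3$. Choose the largest $j$ for which $\Delta=\Delta_j$ satisfies $\Delta^{d+1}\le H^{1/8}$. Then $\eta=2^{-j/4}\lesssim H^{-c}$.

For $p\in B\cup\{1\}$ and each residue $a$ modulo $p$, apply Lemma 5 and Proposition 7, with $j_0=j$, to $f(a+p\,\cdot)$. Transport each tile $(I,\xi)$ to the interval $X=a+p\cdot(7I)$ and the polynomial $\xi((\cdot-a)/p)$. Call the resulting list $\mathcal L_{p,a}$. Its counting function $n_{p,a}=\sum_{\mathcal L_{p,a}}1_X$ satisfies
$$\frac1p\sum_{a\bmod p}\|n_{p,a}\|_2^2\le\Delta|F|.\tag{10}$$

We also obtain sets $E^{(p)}$ with $|E^{(p)}|\lesssim\eta^4|F|$, and scales $N_p=N_p(x,P)=p2^{k_j}$, such that
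$$V^{u_p}_{[N_p,\infty)}(fe(P))(x)\le C\eta+1_{E^{(p)}}(x)\mathcal V^{u_p}f(x).\tag{11}$$
If $N_p>p$, then (4) provides $(X,\xi)\in\mathcal L_{p,x}$ such that
$$\begin{gathered}[x-N_p,x+N_p]\subset X,\\ e(P-\xi)\text{ is }(2\Delta/N_p)\text{-Lipschitz on }[x-N_p,x+N_p]\cap(x+p\mathbb Z).\end{gathered}\tag{12}$$

**Step 2: large scales.** Divide $B$ into $O(H^{1/2})$ groups of $O(H^{1/2})$ primes. Let $\mathcal G$ consist of $(1,1)$ and all pairs of distinct primes in the same group. Then $|\mathcal G|\lesssim H^{3/2}$. Put
$$N_*=N_*(x,P)=\max\Big(L,\ \max_{(p,p')\in\mathcal G}\min(N_p,N_{p'})\Big).$$
We have $N_1\le N_*$, and at most one prime in each group has $N_p>N_*$. Use Cauchy–Schwarz for those primes and (11) for the rest:
$$V^\nu_{[N_*,\infty)}(fe(P))\lesssim H\eta+H1_{E^{(1)}}\mathcal Vf+\sum_{p\in B}1_{E^{(p)}}\mathcal V^{u_p}f+H^{1/4}\Big(\sum_{p\in B}(\mathcal V^{u_p}f)^2\Big)^{1/2}.\tag{13}$$
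The right side does not depend on $P$. By Hölder and (9) with $s=4$ and $s=2$, its last three terms have $\ell^2$ norm $O\big((H\eta+H^{3/4})|F|^{1/2}\big)$.

**Step 3: reconstructing the phase.** A *datum* $\omega$ consists of a pair $(p,p')\in\mathcal G$, a residue $a$ modulo $pp'$, and elements $(X,\xi)\in\mathcal L_{p,a}$ and $(X',\xi')\in\mathcal L_{p',a}$.

Call a dyadic interval $J$ *admissible for $\omega$* if $|J|\ge L/4$, $3J\subset X\cap X'$, and some $\zeta\in\mathcal P$ has both of the following properties:

- $e(\zeta-\xi)$ is $(\Delta/|J|)$-Lipschitz on $3J\cap(a+p\mathbb Z)$;
- $e(\zeta-\xi')$ is $(\Delta/|J|)$-Lipschitz on $3J\cap(a+p'\mathbb Z)$.

The maximal admissible intervals are disjoint subsets of $X\cap X'$. For each of them fix one such polynomial $\zeta_{\omega,J}$. These choices do not depend on $x$ or $P$.

Now fix $x,P$ with $N_*>L$. A pair attaining $N_*$, together with (12), gives a datum $\omega$ with $x\equiv a\pmod{pp'}$. Let $J_0\ni x$ be dyadic with $N_*/4<|J_0|\le N_*/2$. It is admissible, with $\zeta=P$.

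Let $J\supseteq J_0$ be maximal admissible, and put $R=P-\zeta_{\omega,J}$. Then $e(R)$ is $(2\Delta/|J_0|)$-Lipschitz on each of the two progressions inside $3J_0$.

Write $R(x+n)=\sum_i\beta_in^i$. For $1\le m\le|J_0|/(4p\Delta)$ we have
$$|e(R(x+pm))-e(R(x))|\le1/2.$$
Apply (Q2) with $\delta=1/2$, and do the same for $p'$. We obtain $q,q'=O(1)$ and integers $b_i,b_i'$ such that, for $1\le i\le d$,
$$\beta_i=\frac{b_i}{qp^i}+O\big((\Delta/N_*)^i\big)=\frac{b_i'}{q'(p')^i}+O\big((\Delta/N_*)^i\big).$$
Distinct fractions of these two forms differ by $\gtrsim W^{-d}$, whereas $\Delta/N_*\le W^{-d-3}$. So the two fractions are equal. Since $p$ and $p'$ are coprime, their common value lies in $(qq')^{-1}\mathbb Z$.

Consequently there is $\rho\in\mathcal R(C)$ such that
$$fe(P)=g\chi,\qquad g=fe(\zeta_{\omega,J}+\rho),$$
where $\chi$ is unimodular and $O(\Delta^d/N_*)$-Lipschitz on $[x-2N_*,x+2N_*]$.

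**Step 4: the periodic model.** Divide $\mathbb Z$ into periods $Y=[iW,(i+1)W)$, and define
$$\Pi g(y)=\frac1W\sum_{z\in Y}\nu(y-z)g(z)\qquad(y\in Y).$$
Let $y_Y\in Y$ be congruent to $x$ modulo $W$, and put $K_N(n)=N^{-\kappa}K(n)1_{|n|\le N}$. Since $\nu$ is $W$-periodic,
$$T_N^\nu(g\chi)(x)-T_N^{u_W}(\chi\Pi g)(x)=\sum_Y\sum_{z\in Y}\nu(x-z)g(z)\big[\chi(z)K_N(x-z)-\chi(y_Y)K_N(x-y_Y)\big].$$

We have $\sum_{z\in Y}|\nu(x-z)|\le2HW$. On a range $[N_0,2N_0]\cap[L,N_*]$ with $N_0\ge L$, the displayed difference therefore has total variation $O(H)$.

Its oscillation on that range is $O(HW\Delta^d/N_0)$. Indeed, $O(1)$ periods meet an endpoint of summation, and each costs $O(HW/N_0)$. Each of the other $O(N_0/W)$ periods costs $O(HW^2\Delta^d/N_0^2)$.

By (1), summed over $N_0=L,2L,4L,\dots$, the difference has $r$-variation
$$O\big(H(W\Delta^d/L)^{1/2}\big)=O(1).$$

Let $U$ be the operator $V+M$, applied separately on each residue class modulo $W$, with the class identified with $\mathbb Z$. It is bounded on $\ell^2$ of each class. Since $[x-N_*,x+N_*]\subset9J$, identity (8) and Lemma 4(3) give
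$$V^\nu_{[L,N_*]}(fe(P))(x)\lesssim1+\Delta^d\,U(1_{9J}\Pi g)(x).\tag{14}$$

**Step 5: orthogonality.** Give a period $Y$ the uniform probability measure. On $Y$,
$$\Pi g=\sum_{t\in B}\alpha_tg_t,\qquad g_t=\mathbb E(g\mid y\bmod t)-\mathbb Eg.$$
By the Chinese remainder theorem, the $g_t$ are independent and have mean zero. They are the projections of $g$ onto mutually orthogonal subspaces. Thus $\sum_t\mathbb E|g_t|^2\le1$, and also $|g_t|\le2$.

Conditioning on $y\equiv a\pmod{pp'}$ fixes at most two of the $g_t$ and leaves the joint law of the others unchanged. Hence
$$\mathbb E\big(|\Pi g|^2\mid y\equiv a\bmod pp'\big)\le17.$$
Since $|J|\ge W$ and $pp'$ divides $W$, it follows that
$$\sum_{x\equiv a\ (pp')}U(1_{9J}\Pi g)(x)^2\lesssim\frac{|J|}{pp'}.$$

Define $G\ge0$ by
$$G(x)^2=\sum_\omega\ \sum_{J\text{ maximal}}\ \sum_{\rho\in\mathcal R(C)}1_{x\equiv a\ (pp')}\,U\big(1_{9J}\Pi(fe(\zeta_{\omega,J}+\rho))\big)(x)^2.$$
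The right side of (14) is at most $1+\Delta^dG(x)$, for every $P$. For each datum, $\sum_J|J|\le|X\cap X'|$. Cauchy–Schwarz and (10) now give
$$\|G\|_2^2\lesssim\sum_{(p,p')\in\mathcal G}\frac1{pp'}\sum_{a\bmod pp'}\sum_yn_{p,a}(y)n_{p',a}(y)\lesssim H^{3/2}\Delta|F|.$$

Combine this with (13), and recall that $\Delta^{d+1}\le H^{1/8}$. The operator $\mathcal S=H^{-1}\mathcal B$ satisfies
$$\mathcal Sf\lesssim H^{-c}+Z,\qquad\|Z\|_2\lesssim H^{-c}|F|^{1/2}.$$
Therefore
$$\|\mathcal Sf\|_3^3\lesssim H^{-c}\|\mathcal Sf\|_2^2+\|Z\|_2\|\mathcal Sf\|_4^2\lesssim H^{-c}|F|.$$
Principle (I) completes the proof. ∎

## 6. Proof of Theorem 2

Let $\mu,\varphi,\tau$ be the Möbius, totient and divisor functions. For primes $p$ and squarefree $q$, put
$$v_p=-\frac{u_p-1}{p-1},\qquad v_q=\prod_{p\mid q}v_p=\frac1{\varphi(q)}\sum_{t\mid q}\mu(t)u_t.$$
Thus $v_q$ is $\mu(q)/\varphi(q)$ times the Ramanujan sum. All sums over $q$ below are over squarefree integers. Put $\Lambda_{\le Q}=\sum_{q\le Q}v_q$.

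### 6.1. Gowers uniformity

Put $\partial_hw(n)=w(n)\overline{w(n+h)}$, and let $\partial_h=\partial_{h_1}\cdots\partial_{h_t}$ for $h\in\mathbb Z^t$. The Gowers norm is defined by
$$\|w\|_{U^t[N]}^{2^t}=\frac{\sum_{n,h}\partial_h(w1_{[1,N]})(n)}{\sum_{n,h}\partial_h1_{[1,N]}(n)}.$$
We quote one further result.

**(Q3)** *Let $z=\exp((\log N)^{1/10})$ and $\Lambda^\sharp(n)=\prod_{p<z}\frac p{p-1}1_{p\nmid n}$. For all $t\ge2$ and $A>0$,*
$$\|\Lambda-\Lambda^\sharp\|_{U^t[N]}\lesssim_{t,A}(\log N)^{-A}.$$

This is Leng's theorem [Len, Theorem 6], with the Siegel-zero correction removed by [TT, Theorem 2.5] and Siegel's bound. The constant is ineffective.

The following comparison is of a known type; compare [KMTT, §4]. We include a proof.

**Lemma 9.** *For $1\le Q<z$, we have $\|\Lambda-\Lambda_{\le Q}\|_{U^t[N]}\lesssim_{t,A}Q^{-2^{-t-1}}+(\log N)^{-A}$.*

*Proof.* We may take $N$ large. Since $\Lambda^\sharp=\prod_{p<z}(1+v_p)$, the difference $\Lambda^\sharp-\Lambda_{\le Q}$ is the sum of the $v_q$ with $q>Q$ and all prime factors below $z$. Split this sum at $R=N^{2^{-t-2}}$.

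With $\beta=1/\log z$, the terms with $q>R$ have total modulus at most
$$R^{-\beta}\prod_{p<z}\big(1+p^\beta|v_p(n)|\big)\lesssim R^{-\beta}(\log z)^3\tau(n)^2.$$
The $U^t[N]$ norm is controlled by the normalized $L^{2^t}$ norm, and the moments of $\tau$ are bounded by powers of $\log N$. Since $R^{-\beta}=\exp(-2^{-t-2}(\log N)^{9/10})$, this part is acceptable.

For $Q<q\le R$, expand the $2^t$-th power of the norm as a sum over tuples $(q_\omega)_{\omega\in\{0,1\}^t}$. Each term is an average of $\prod_\omega v_{q_\omega}(n+\omega\cdot h)$ over a convex polytope. This product is bounded by $1$ and has period at most $R^{2^t}$. Replacing every average by the mean over a full period costs $O(R^{2^{t+1}}/N)=O(N^{-1/2})$ in total.

The full mean factors over primes. Let $S_p=\{\omega:p\mid q_\omega\}$. The factor at $p$ is $1$ if $S_p$ is empty, and $0$ if $|S_p|=1$. Otherwise its modulus is at most $(\mathbb E|v_p|)^2=4/p^2$, because the forms $n+\omega\cdot h$ are pairwise independent modulo $p$.

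The primes with $S_p\ne\emptyset$ have product greater than $Q$. So the sum of the full means has modulus at most
$$Q^{-1/2}\prod_p\big(1+O_t(p^{-3/2})\big)\lesssim_tQ^{-1/2}.$$
Together with (Q3), this proves the lemma. ∎

### 6.2. Decomposition

Fix $1<s<\infty$ and a large number $A$. For $Q=1,2,4,\dots$ put
$$w_Q=\sum_{Q/2<q\le Q}v_q,\qquad L_Q=2^{\lceil C_3Q^{1/A}\rceil},$$
where $C_3=C_3(A,d)$ is large. For $n\ne0$, write
$$\Lambda(|n|)=\sum_Qw_Q(n)1_{|n|>L_Q}+\sum_{k\ge1}\mathcal E_k(n),\tag{15}$$
with $\mathcal E_k$ supported on $2^{k-1}<|n|\le2^k$. For all large $k$, we have on this set
$$\mathcal E_k(n)=(\Lambda-\Lambda_{\le Q(k)})(|n|),\qquad Q(k)\approx_Ak^A.$$
Since $\mathcal V^w$ is subadditive in $w$, it suffices to sum the operator norms of the terms in (15).

### 6.3. The main terms

The term $Q=1$ is bounded by Theorem 1.

For $q>1$, write $q=q_0p$, where $p$ is the largest prime factor. Let $y\ge1$ be the power of two with $y<p\le2y$. For fixed $Q,q_0,y$, divide the primes that occur into $O(y/H)$ blocks $B$ of at most $H=\lceil y^{1/(2A)}\rceil$ primes. One block contributes the weight
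$$\frac1{y\varphi(q_0)}\sum_{t\mid q_0}\mu(t)\,u_t\,\nu_B\,1_{|n|>L_Q},\qquad\nu_B=-\sum_{p\in B}\frac y{p-1}(u_p-1).$$

Each $t$ is coprime to the primes of $B$, so $\nu_B(tn)=\nu_B(n)$. As in (8), on each residue class modulo $t$ we obtain the operator of Proposition 8 with $L=L_Q/t$. Its hypothesis holds if $C_3$ is large, because $t\le Q$ and $W\le Q^{2Q^{1/(2A)}}$.

Each pair $(q_0,y)$ occurs for at most two values of $Q$. By Mertens' theorem, the sum of all the operator norms is
$$\lesssim\sum_yH^{-c}\sum_{q_0}\frac{\tau(q_0)}{\varphi(q_0)}\le\sum_yy^{-c/(2A)}\prod_{p\le2y}\Big(1+\frac2{p-1}\Big)\lesssim\sum_yy^{-c/(2A)}\log^2(4y).$$
This is finite, since $y$ runs over powers of two.

### 6.4. The error terms

Finitely many values of $k$ contribute a bounded operator, so let $k$ be large. Put $N=2^k$, $w=(\Lambda-\Lambda_{\le Q(k)})1_{[1,N]}$, and
$$\mathcal M_\pm f(x)=\sup_P\Big|\frac1N\sum_nw(n)f(x\pm n)e(P(n))\Big|.$$
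We argue as in [FKMS, §2]. Let $t=d+1$. Applying Cauchy–Schwarz $t$ times removes the phase and gives
$$\mathcal M_\pm f(x)^{2^t}\lesssim N^{-t-1}\sum_{h\in\mathbb Z^t}\sum_n\partial_hw(n)\,\partial_{\pm h}f(x\pm n).$$
Let $|f|\le1_F$. Sum in $x$, and then apply Cauchy–Schwarz in $h$:
$$\|\mathcal M_\pm f\|_{2^t}^{2^t}\lesssim|F|N^{-t-1}\sum_h\Big|\sum_n\partial_hw(n)\Big|\lesssim|F|\,\|w\|_{U^{d+2}[N]}^{2^t}.$$
By Lemma 9, $\|w\|_{U^{d+2}[N]}\lesssim_Ak^{-c_dA}$.

The indicator of a subinterval of $[1,N]$ has Fourier transform of $L^1$ norm $O(k)$, and linear phases can be absorbed into $P$. So truncating the sum defining $\mathcal M_\pm$ costs a factor $O(k)$. Partial summation handles the factor $1/n$.

Put $\mathcal Af=N^{-1}|\mathcal E_k|*|f|$, which controls the total variation. By (1),
$$\mathcal V^{\mathcal E_k}f\lesssim\mathcal Af,\qquad\mathcal V^{\mathcal E_k}f\lesssim\big(k(\mathcal M_+f+\mathcal M_-f)\,\mathcal Af\big)^{1/2}.$$
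Moreover,
$$N^{-1}\|\mathcal E_k\|_1\lesssim1+\sum_{q\le Q(k)}\frac{\tau(q)}{\varphi(q)}\lesssim\log^2(2Q(k))\lesssim_Ak.$$

Thus (I) applies to $k^{-1}\mathcal V^{\mathcal E_k}$, with $s_0=2^{d+1}$ and $\vartheta=k^{-c_dA/2}$. It gives
$$\|\mathcal V^{\mathcal E_k}f\|_s\lesssim_Ak^{1-c(s,d)A}\|f\|_s.$$
This is summable in $k$ once $A$ is large enough. Theorem 2 follows. ∎
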